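\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jj}{\mathbf j}

\title[Self-similar singularities of the skew mean curvature flow]{On self-similar singularities of the skew mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the skew mean curvature flow $\partial_tF=JH$ of $n$-dimensional submanifolds of $\R^{n+2}$. For $3\le n\le 6$ we construct infinitely many smooth embedded self-similar solutions which are asymptotic to cones. We then show that each of them describes a one-point singularity of a closed embedded solution, with curvature of size $(T-t)^{-1/2}$, and that this happens in every isotopy class.
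\end{abstract}

\maketitle

\textbf{Keywords:} Skew mean curvature flow, Vortex membrane, Self-similar solution, Type I singularity, Minimal cone

\section{Introduction}

\subsection{Setting of the problem}
Let $M$ be an oriented manifold of dimension $n$. A family of immersions $F(t):M\to\R^{n+2}$ moves by \emph{skew mean curvature} if
\begin{equation}\label{eq:flow}
\partial_tF=JH,
\end{equation}
where $H$ is the mean curvature vector and $J$ is the positive rotation by $\pi/2$ in the normal plane. For $n=1$ this is the binormal flow of vortex filaments. In general it is the Hamiltonian flow of the volume \cite{HV}, and it models vortex membranes in ideal fluids and superfluids \cite{J,Kh,Sh}. The change $F\mapsto c^{-1}F(c^2t)$ preserves \eqref{eq:flow}. Accordingly, a singularity at time $T$ is of \emph{Type I} if the second fundamental form obeys
$$
\sup|A(t)|\lesssim (T-t)^{-1/2}.
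$$
We ask whether \eqref{eq:flow} has self-similar solutions that can arise from closed submanifolds, and whether Type I singularities occur.\\

Closed curves never become singular. For $n\ge2$ the flow is a quasilinear Schr\"odinger system. Local existence and uniqueness for closed submanifolds is due to Song and Sun \cite{SS} and Song \cite{S}. Small perturbations of a plane have been studied in depth \cite{HT,HLT,LSZZ}, and they are global at critical regularity for $n\ge3$ \cite{SZZ}.\\

Less is known about large solutions. Khesin and Yang \cite{KY} found that a product $S^m\times S^l$ of round spheres with $0<m<l$ collapses in finite time. In their example the curvature becomes infinite at every point, at the rate $(T-t)^{-l/(l-m)}$, so the singularity is not of Type I. To our knowledge neither a Type I singularity of a closed solution nor a non-flat asymptotically conical self-similar solution was known for $n\ge 2$.\\

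The submanifolds $\sqrt{-2t}\,\Sigma$, $t<0$, move by \eqref{eq:flow} up to reparametrization exactly when the position vector $X$ of $\Sigma$ satisfies
\begin{equation}\label{eq:profile}
H=JX^\perp.
\end{equation}
There are two things to do. The first is to solve \eqref{eq:profile} with the right behaviour at infinity. A typical solution carries a wave with phase $|X|^2/2$, and then the flow is not smooth up to $t=0$ anywhere. This is the case for the self-similar filaments of Guti\'errez, Rivas and Vega \cite{GRV}. As for the nonlinear Schr\"odinger equation (see for instance \cite{BMR}), this wave has to be removed. The second is to pass from the non-compact profile to a closed solution of a quasilinear equation.

\subsection{Existence of self-similar profiles}
Fix integers $p,q\ge1$, put $n=p+q+1$, and split $\R^{n+2}=\R^{p+1}\times\R^{q+1}\times\R$. The minimal cone
$$
C_\infty=\{(X_1,X_2,0)\ |\ q|X_1|^2=p|X_2|^2\}
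$$
is a singular solution of \eqref{eq:profile}. It is the asymptotic cone of a smooth minimal hypersurface $\Sigma_*\cong S^p\times\R^{q+1}$ of $\R^{n+1}\times\{0\}$, which is a stationary solution of \eqref{eq:flow}. We assume
\begin{equation}\label{eq:range}
3\le n\le6,\qquad\text{so that}\qquad \omega:=\sqrt{n-1-\tfrac{(n-2)^2}{4}}>0 .
\end{equation}
In this range $\Sigma_*$ oscillates around $C_\infty$.

\begin{theorem}[Self-similar profiles]\label{thm:profiles}
Assume \eqref{eq:range}. For every large $k\in\mathbb N$, equation \eqref{eq:profile} has a smooth, properly embedded, $O(p+1)\times O(q+1)$-invariant solution $\Sigma_k\cong S^p\times\R^{q+1}$. Moreover:

\smallskip\noindent\emph{(i) Behaviour at infinity:} on compact subsets of $\R^{n+2}\setminus\{0\}$, the family $\sqrt{-2t}\,\Sigma_k$ extends smoothly to $t=0$, where it equals a cone $C_k$ over a product of two round spheres. For all $l\ge0$,
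$$
|\nabla^lA|\lesssim_{k,l}(1+|X|)^{-1-l}\quad\text{on }\Sigma_k .
$$
As $k\to\infty$, $\Sigma_k\to C_\infty$ smoothly on compact subsets of $\R^{n+2}\setminus\{0\}$.

\smallskip\noindent\emph{(ii) Behaviour at the origin:} there are $\mu_k>0$ with $\mu_{k+1}/\mu_k\to e^{-\pi/\omega}$ such that $\mu_k^{-1}\Sigma_k\to\Sigma_*$ smoothly on compact sets, and
$$
\sup_{\Sigma_k}|A|\gtrsim\mu_k^{-1},\qquad 0<\sup_{\Sigma_k}|H|\lesssim\mu_k .
$$
\end{theorem}

The proof joins a small copy of $\Sigma_*$ to a perturbation of $C_\infty$. This matching scheme has been used for parabolic equations in \cite{BB,CRS} and for the semilinear wave equation in \cite{K}; see also \cite{AK} for Ricci solitons near unstable cones. In our case the matching has four conditions, and the outer problem has an irregular singular point at infinity. The required transversality is read off from the asymptotics of two ${}_2F_3$ functions.

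\subsection{Formation of singularities}
Every profile of Theorem \ref{thm:profiles} is realized by closed solutions, and the final shape can be prescribed freely away from the singular point.

\begin{theorem}[Type I singularities]\label{thm:blowup}
Let $\Sigma=\Sigma_k$ and $C=C_k$ be as in Theorem \ref{thm:profiles}. Let $M_0\subset\R^{n+2}$ be a compact set such that $M_0\setminus\{0\}$ is a smooth oriented embedded $n$-dimensional submanifold which coincides with $C$, orientation included, in the unit ball. Then there are $T>0$ and a smooth solution $M_t$, $t\in[-T,0)$, of \eqref{eq:flow} by closed embedded submanifolds with the following behaviour as $t\to0$.

\smallskip\noindent\emph{1. Shape.} $M_t\to M_0$ smoothly on compact subsets of $\R^{n+2}\setminus\{0\}$, and $(-2t)^{-1/2}M_t\to\Sigma$ smoothly on compact subsets of $\R^{n+2}$.

\smallskip\noindent\emph{2. Rate.}
$$
\sqrt{-2t}\,\sup_{M_t}|A|\to\sup_\Sigma|A|,\qquad \sqrt{-2t}\,\sup_{M_t}|H|\to\sup_\Sigma|H| .
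$$
\noindent\emph{3. Integral norms.} $\int_{M_t}|A|^\alpha$ stays bounded for $1\le\alpha<n$, and for some $c>0$
$$
\int_{M_t}|A|^n=(c+o(1))\,\big|\log|t|\big| .
$$
The set $M_0$ can be chosen so that $M_t$ is isotopic to any given closed connected oriented embedded $n$-dimensional submanifold of $\R^{n+2}$, for instance to the round sphere.
\end{theorem}

\noindent{\bf Comments on the results}\\\\
\emph{1. Passage to closed solutions.} We build an approximate solution whose error vanishes to infinite order at $t=0$, and we solve backward from times close to $0$. Backward constructions of singular solutions go back to \cite{Me,BW}, and the use of approximations of very high order is familiar from \cite{KST}. No spectral information is needed. We only need an energy estimate without loss of derivatives and with a constant of size $1/|t|$. It is obtained by comparing second fundamental forms, in the spirit of the uniqueness proof in \cite{S}.\\\\
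\emph{2. Size of the mean curvature.} By Theorem \ref{thm:profiles} (ii), the limit of $\sqrt{-2t}\sup|H|$ can be made arbitrarily small. Thus smallness of this scale invariant quantity does not prevent a Type I singularity.\\\\
\emph{3. What is not covered.} We do not treat $n=2$, where the cone $C_\infty$ is not available, nor $n\ge7$, where the oscillation disappears. We make no claim about the stability of the singularities.

\section{Notations}\label{sec:notations}

\noindent\underline{\emph{Invariant submanifolds}}. To a curve $\gamma=(x,y,z)$ with $x>0$, $y\ge0$ we associate
$$
\Sigma_\gamma=\{(x\Theta_1,y\Theta_2,z)\ |\ \Theta_1\in S^p,\ \Theta_2\in S^q\}.
$$
Let $s$ be arclength, $\tau=d\gamma/ds$ and $w=x^py^q$. The normal plane of $\Sigma_\gamma$ is identified with $\tau^\perp\subset\R^3$. Then $H=d\tau/ds-(\nabla\log w)^\perp$, and we orient $\Sigma_\gamma$ so that $J=\tau\times$. Equation \eqref{eq:profile} becomes
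\begin{equation}\label{eq:curve}
\frac{d\tau}{ds}=(\nabla\log w)^\perp+\tau\times\gamma .
\end{equation}

\noindent\underline{\emph{Graphs over the cone}}. Define $\theta_0\in(0,\pi/2)$ by $\tan^2\theta_0=q/p$, and let
$$
e_0=(\cos\theta_0,\sin\theta_0,0),\qquad e_1=(-\sin\theta_0,\cos\theta_0,0),\qquad e_z=(0,0,1).
$$
The ray $\R_+e_0$ generates $C_\infty$. We consider graphs
$$
\gamma=re_0+u(r)e_1+v(r)e_z,\qquad W=(u,v),\qquad D=W-rW' .
$$
Along such a graph $|X^\perp|\le|D|$. In these coordinates $\partial_u\log w=\ell(u/r)/r$ and $\partial_r\log w=(n-1-\frac ur\ell(u/r))/r$, where
$$
\ell(\xi)=\frac{d}{d\xi}\log\big[(\cos\theta_0-\xi\sin\theta_0)^p(\sin\theta_0+\xi\cos\theta_0)^q\big]=-(n-1)\xi+O(\xi^2).
$$
For a vector $K=(K_0,\tilde K)\in\R\times\R^2$, the equation $d\tau/ds=K^\perp$ is equivalent to $W''=(1+|W'|^2)(\tilde K-K_0W')$. With $\jj(u,v)=(-v,u)$ we have
$$
\tau\times\gamma=(1+|W'|^2)^{-1/2}(-W'\cdot\jj D,\ \jj D).
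$$
Hence \eqref{eq:curve} takes the form
\begin{equation}\label{eq:graph}
W''=r^{-1}b(W/r,W')+B(W')D,
\end{equation}
where, for $\xi,P\in\R^2$ and $\xi$ small,
\begin{equation}\label{eq:bB}
\begin{aligned}
b(\xi,P)&=(1+|P|^2)\big[(\ell(\xi_1),0)-(n-1-\xi_1\ell(\xi_1))P\big],\\
B(P)&=\sqrt{1+|P|^2}\,(\mathrm{Id}+P\otimes P)\,\jj .
\end{aligned}
\end{equation}
The matrix $B(P)$ is invertible, and it is skew-adjoint for the inner product with matrix $(\mathrm{Id}+P\otimes P)^{-1}$.\\

\noindent\underline{\emph{Further notation}}. We set
$$
\Lambda=r\partial_r,\qquad \sigma=1-\tfrac n2+i\omega,\qquad Y[W]=(u,\ \Lambda u,\ r^{-2}v,\ r^{-2}\Lambda v).
$$

\section{Construction of exterior solutions}

In this section we describe the solutions of \eqref{eq:graph} near the cone that do not oscillate at infinity, and we locate their tangent space among the solutions of the linearized equation.

\subsection{Fundamental solutions}
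The linearization of \eqref{eq:graph} at $W=0$ is
\begin{equation}\label{eq:linear}
(\Lambda-\sigma)(\Lambda-\bar\sigma)u=r^2(\Lambda-1)v,\qquad \Lambda(\Lambda+n-2)v=-r^2(\Lambda-1)u .
\end{equation}
In terms of $Y=Y[W]$ it reads $\Lambda Y=(\mathcal A+r^4\mathcal B)Y$, with
$$
\mathcal A=\begin{pmatrix}0&1&0&0\\1-n&2-n&0&0\\0&0&-2&1\\1&-1&0&-n\end{pmatrix},\qquad
\mathcal B=\begin{pmatrix}0&0&0&0\\0&0&-1&1\\0&0&0&0\\0&0&0&0\end{pmatrix}.
$$
The eigenvalues of $\mathcal A$ are $\kappa_+=\sigma$, $\kappa_-=\bar\sigma$, $\kappa_0=-2$ and $\kappa_1=-n$. The eigenvectors are
$$
f_+=(1,\sigma,*,*),\qquad f_-=\bar f_+,\qquad f_0=(0,0,1,0),\qquad f_1=(0,0,1,2-n).
$$
By \eqref{eq:range},
\begin{equation}\label{eq:kappa}
\Re\kappa_j\le1-\tfrac n2\quad\text{for all } j\in\{+,-,0,1\}.
\end{equation}

We say that a function on $[1,\infty)$ is \emph{non-oscillating} if it equals a finite linear combination of integer powers of $r$ up to an error $O(r^{-n-2})$.

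\begin{lemma}[Fundamental solutions]\label{lem:fundamental}
Equation \eqref{eq:linear} has a basis of solutions $Z_+$, $Z_-=\bar Z_+$, $Z_0$, $Z_1$, with $Z_0$ and $Z_1$ real, such that:

\noindent\emph{(i)} As $r\to0$, the vectors $Y_j=Y[Z_j]$ satisfy $Y_j=r^{\kappa_j}(f_j+o(1))$. Also $Y_0=r^{-2}f_0+O(r^2)$.

\noindent\emph{(ii)} Neither $Z_0$ nor $\Re(cZ_+)$, for $c\in\mathbb C\setminus\{0\}$, is non-oscillating.
\end{lemma}

\begin{proof}
(i) For $Z_+$ we insert $u=\sum_{k\ge0} u_kr^{\sigma+4k}$ and $v=\sum_{k\ge0} v_kr^{\sigma+2+4k}$, with $u_0=1$, into \eqref{eq:linear}. This gives
$$
\begin{aligned}
(\sigma+4k+2)(\sigma+4k+n)\,v_k&=-(\sigma+4k-1)\,u_k,\\
(4k+4)(4k+4+2i\omega)\,u_{k+1}&=(\sigma+4k+1)\,v_k .
\end{aligned}
$$
The series converge for all $r>0$, and the first component of $Z_+$ is
\begin{equation}\label{eq:Zplus}
u=r^\sigma\,{}_2F_3\Big(\frac{\sigma-1}4,\frac{\sigma+1}4;\ 1+\frac{i\omega}2,\frac{\sigma+2}4,\frac{\sigma+n}4;\ -\frac{r^4}{16}\Big).
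\end{equation}
For $Z_0$ we insert $v=\sum v_kr^{4k}$ and $u=\sum u_kr^{4k+2}$, with $v_0=1$. Now
$$
\begin{aligned}
(4k+2-\sigma)(4k+2-\bar\sigma)\,u_k&=(4k-1)\,v_k,\\
(4k+4)(4k+n+2)\,v_{k+1}&=-(4k+1)\,u_k,
\end{aligned}
$$
so the second component of $Z_0$ is
\begin{equation}\label{eq:Zzero}
v={}_2F_3\Big(-\frac14,\frac14;\ \frac{n+2}4,\frac{2-\sigma}4,\frac{2-\bar\sigma}4;\ -\frac{r^4}{16}\Big).
\end{equation}
The solution $Z_1$ is given by the method of Frobenius at the regular singular point $r=0$. It may contain a logarithm in its lower order terms.

(ii) We use the following classical expansion \cite[\S16.11]{DLMF}. Suppose that $\mathsf a_1-\mathsf a_2\notin\mathbb Z$ and that no $\mathsf a_l$ or $\mathsf b_l$ is a non-positive integer. As $\mathsf z\to+\infty$, the function ${}_2F_3(\mathsf a;\mathsf b;-\mathsf z)$ is the sum of an asymptotic series in the powers $\mathsf z^{-\mathsf a_l-k}$, $k\ge0$, and of
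$$
\frac{\prod\Gamma(\mathsf b_l)}{\sqrt\pi\prod\Gamma(\mathsf a_l)}\ \mathsf z^{\nu/2}\Big[\cos\Big(2\sqrt{\mathsf z}+\frac{\pi\nu}2\Big)+O(\mathsf z^{-1/2})\Big],\qquad \nu=\sum\mathsf a_l-\sum\mathsf b_l+\frac12 .
$$
In both \eqref{eq:Zplus} and \eqref{eq:Zzero} the series contributes the powers $r^{1-2k}$.

In \eqref{eq:Zzero} we have $\nu=-\frac{n+1}2$. The remaining term is a non-zero multiple of $r^{-n-1}\cos(r^2/2+\pi\nu/2)$, up to $O(r^{-n-3})$. This proves the claim for $Z_0$.

In \eqref{eq:Zplus} we have $\nu=-1-\frac n4-\frac{i\omega}2$, so $\sigma+2\nu=-n-1$. With $\beta=\pi\nu/2$, the remaining term of $\Re(cu)$ is
$$
r^{-n-1}\big[\Re(c'\cos\beta)\cos(r^2/2)-\Re(c'\sin\beta)\sin(r^2/2)\big]+O(r^{-n-3}),
$$
where $c'\neq0$. Since $\beta$ is not real, $\tan\beta$ is not real. Hence the two coefficients cannot both vanish.
\end{proof}

\subsection{Exterior solutions}

\begin{proposition}[Exterior solutions]\label{prop:exterior}
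For every small $a\in\R^2$ there is a solution $W_a$ of \eqref{eq:graph} on $[1,\infty)$ with the following properties.

\noindent\emph{(i)} $W_a$ has an asymptotic expansion $\sum_{k\ge0}a^{(k)}r^{1-2k}$ with $a^{(0)}=a$, which can be differentiated term by term any number of times. Also
$$
r^{-1}|W_a|+|W_a'|+r|W_a-rW_a'|\lesssim|a| .
$$
\emph{(ii)} The map $a\mapsto Y[W_a](1)$ is continuous, and
$$
Y[W_a](1)=Y[N_a](1)+O(|a|^2).
$$
Here $N_a$ is a non-oscillating solution of \eqref{eq:linear}, linear in $a$, with $N_a/r\to a$ as $r\to\infty$.
\end{proposition}

\begin{proof}
\textbf{Step 1} (Formal solution): Put $\xi=W/r$. Then \eqref{eq:graph} is the system
\begin{equation}\label{eq:xiD}
\xi'=-r^{-2}D,\qquad D'=-rB(P)D-b(\xi,P),\qquad P=\xi-D/r .
\end{equation}
The series $\xi=\sum a^{(k)}r^{-2k}$ and $D=\sum 2k\,a^{(k)}r^{1-2k}$ satisfy the first equation. At order $r^{2-2k}$, $k\ge1$, the second equation expresses $2kB(a)a^{(k)}$ in terms of $a^{(0)},\dots,a^{(k-1)}$. This determines every $a^{(k)}$ as a smooth function of $a$ which vanishes at $a=0$.\\\\
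\textbf{Step 2} (Exact solution): Let $\xi_N,D_N,P_N$ be the sums over $k\le N$, and put
$$
R=(R_1,R_2)=\big(r(\xi-\xi_N),\ D-D_N\big).
$$
Then $R_1'=(R_1-R_2)/r$ and $P-P_N=(R_1-R_2)/r$. Since $D_N=O(r^{-1})$, the system \eqref{eq:xiD} becomes
\begin{equation}\label{eq:R}
R'=L_a(r)R+g_a(r)+Q_a(r,R),\qquad L_a=-r\begin{pmatrix}0&0\\0&B(P_N)\end{pmatrix}+O(r^{-1}).
\end{equation}
Here $|g_a|\lesssim|a|r^{-2N}$, $Q_a(r,0)=0$ and $|\partial_RQ_a|\lesssim|R|$ for $|R|\le1$. For $r$ larger than some $r_N$, the constant in $O(r^{-1})$ does not depend on $N$.

The large term of $L_a$ is skew-adjoint for the quadratic form
$$
|R_1|^2+R_2\cdot(\mathrm{Id}+P_N\otimes P_N)^{-1}R_2 ,
$$
and $P_N'=O(r^{-3})$. Hence the propagator of $L_a$ satisfies
\begin{equation}\label{eq:propagator}
\|U_a(r,r')\|\lesssim(r'/r)^{C_0}\qquad\text{for } r'\ge r\ge r_N,
\end{equation}
with $C_0$ independent of $N$. Take $N>C_0+n$ and increase $r_N$ if necessary. Then
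$$
R\mapsto-\int_r^\infty U_a(r,r')\,\big(g_a+Q_a(r',R)\big)\,dr'
$$
is a contraction of a ball of radius $O(|a|)$ for the norm $\sup_{r\ge r_N}r^{2N-1}|R|$. Its fixed point $R_a$ solves \eqref{eq:R}.

The difference of two solutions of \eqref{eq:R} of size $O(r^{1-2N})$ solves a linear equation with matrix $L_a+O(r^{1-2N})$. Its propagator also satisfies \eqref{eq:propagator}, so the difference is zero. Consequently the solution of \eqref{eq:xiD} that we have found does not depend on $N$, and it has the full expansion of Step 1. By \eqref{eq:R}, a derivative of the remainder costs at most one power of $r$. As $N$ is arbitrary, the expansion can be differentiated.\\\\
\textbf{Step 3} (Dependence on $a$): Fix $N>C_0+n$. We have $L_a-L_{a'}=O(|a-a'|r)$. So $R_a-R_{a'}$ solves a linear equation of the kind just considered, with a source $O(|a-a'|r^{2-2N})$. Therefore $|R_a-R_{a'}|\lesssim|a-a'|r^{3-2N}$.

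Let $R_a^{\rm lin}=O(|a|r^{1-2N})$ be the solution of $R'=L_0R+(\partial_ag)|_{a=0}\,a$ given by integration from infinity. Then $R_a-R^{\rm lin}_a$ solves the equation with matrix $L_0$ and a source $O(|a|^2r^{2-2N})$, so it is $O(|a|^2r^{3-2N})$. The function
$$
N_a=r\,(\partial_a\xi_N)|_{a=0}\,a+(R^{\rm lin}_a)_1
$$
solves \eqref{eq:linear} and is non-oscillating. This proves the proposition with $r_N$ in place of $1$. Since $W=0$ solves \eqref{eq:graph}, smooth dependence on initial data extends the solutions and the estimates to $[1,r_N]$ for small $a$.
\end{proof}

\begin{corollary}[Transversality]\label{cor:transversal}
The map $(c,a)\mapsto\Re(cZ_+)+N_a$ is an isomorphism from $\mathbb C\times\R^2$ onto the space of real solutions of \eqref{eq:linear}. There are $c_*\in\mathbb C\setminus\{0\}$ and $a_*\in\R^2$ such that
\begin{equation}\label{eq:cstar}
Z_0+\Re(c_*Z_+)=N_{a_*}.
\end{equation}
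\end{corollary}

\begin{proof}
If $\Re(cZ_+)+N_a=0$, then $c=0$ by Lemma \ref{lem:fundamental} (ii), and so $a=0$. Both spaces have dimension four, which proves the first claim and gives \eqref{eq:cstar}. If $c_*$ were zero, $Z_0$ would be non-oscillating.
\end{proof}

\section{Construction of interior solutions}

We now start from the axis $y=0$, at distance $\mu\ll1$ from the origin, and follow the solution up to $r=1$. Let $\gamma_{\mu,\zeta}$ be the solution of \eqref{eq:curve} with
$$
\gamma(0)=(\mu,0,\zeta),\qquad\tau(0)=(0,1,0).
$$
Write $\gamma_{\mu,\zeta}(s)=\mu\hat\gamma(s/\mu)+\zeta e_z$. Then $\hat\gamma(0)=(1,0,0)$ and
\begin{equation}\label{eq:rescaled}
\frac{d\hat\tau}{ds}=(\nabla\log w)^\perp+\hat\tau\times(\beta_1\hat\gamma+\beta_2e_z),\qquad(\beta_1,\beta_2)=(\mu^2,\mu\zeta).
\end{equation}

\begin{lemma}[Solutions from the axis]\label{lem:axis}
For $(\beta_1,\beta_2)$ in a bounded set, this initial value problem has a unique local solution. It generates a smooth submanifold, which depends continuously on $(\beta_1,\beta_2)$ in the smooth topology.
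\end{lemma}

\begin{proof}
Near the axis write $V=(x,z)$ as a function of $y$. The equation is
$$
V''+\frac qyV'=f(y,V,V')-\frac qy|V'|^2V',\qquad V(0)=(1,0),\quad V'(0)=0,
$$
with $f$ smooth in its arguments and in the parameters. For $U=V'/y$ it becomes
$$
U(y)=y^{-q-1}\int_0^y\big[t^qf(t,V,tU)-q\,t^{q+2}|U|^2U\big]dt,\qquad V(y)=V(0)+\int_0^ytU\,dt .
$$
This is a contraction on a ball of $C^0([0,y_0])$ for $y_0$ small. The function $X_2\mapsto V(|X_2|)$ is then $C^2$ near $0\in\R^{q+1}$. It solves the elliptic system for graphs with prescribed mean curvature, so Schauder estimates give the remaining statements.
\end{proof}

For $\beta_1=\beta_2=0$ the solution $\gamma_*$ lies in the plane $z=0$ and generates the minimal hypersurface $\Sigma_*$. Its properties are known, see \cite{Al,Ma}. We include the short proof.

\begin{lemma}[The stationary solution]\label{lem:soliton}
The curve $\gamma_*$ is defined for all $s\ge0$, its coordinates $x$ and $y$ are increasing, and $\tau\cdot e_0$ has a positive lower bound. It is the graph of $(u_*,0)$, and there is $c_0\in\mathbb C\setminus\{0\}$ with
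\begin{equation}\label{eq:tail}
\Lambda^lu_*(r)=\Lambda^l\Re(c_0r^\sigma)+O_{r\to\infty}(r^{1-n}),\qquad l=0,1 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\gamma_*=\rho(\cos\varphi,\sin\varphi)$ and $\tau=(\cos\theta,\sin\theta)$. Then
$$
\frac{d\theta}{ds}=\frac{q\cos\theta}y-\frac{p\sin\theta}x,\qquad\theta(0)=\frac\pi2,\qquad\frac{d\theta}{ds}(0)=-\frac p{q+1}.
$$
So $0<\theta<\pi/2$ for all $s>0$, which gives the first claims. In the variable $\int ds/\rho$, which tends to infinity, the pair $(\varphi,\theta)$ solves
$$
\dot\varphi=\sin(\theta-\varphi),\qquad\dot\theta=\frac{q\cos\theta}{\sin\varphi}-\frac{p\sin\theta}{\cos\varphi}.
$$
The quantity $\cos^p\varphi\,\sin^q\varphi\,\cos(\theta-\varphi)$ has derivative $n\cos^p\varphi\,\sin^q\varphi\,\sin^2(\theta-\varphi)$. Hence $\varphi$ stays away from $0$ and $\pi/2$ for large $s$, and the limit set of the orbit is an invariant subset of $\{\theta=\varphi\}$. The only such set is the point $(\theta_0,\theta_0)$.

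Thus $(u_*/r,u_*')\to0$. This pair solves an autonomous system in $\log r$, obtained by dropping the last term of \eqref{eq:graph}. The eigenvalues at the origin are $-\frac n2\pm i\omega$. A non-zero orbit that converges to such a focus equals a non-zero solution of the linearized system up to a quadratic error, which is here $O(r^{-n})$. This is \eqref{eq:tail}.
\end{proof}

\begin{proposition}[Interior solutions]\label{prop:interior}
Let $\bar\eta\ge1$ and $\delta\in(0,1)$. There are $h\in\R$ and $\mu_0>0$ such that the following holds for $0<\mu<\mu_0$ and $|\eta|\le\bar\eta$. Put
$$
\eps=\mu^{n/2},\qquad\zeta=\eps\eta-h\mu^3 .
$$
Then $|\zeta|\le\mu^{5/4}$, and up to $r=1$ the curve $\gamma_{\mu,\zeta}$ is the graph of a function $W$, with $x,y>0$ for $s>0$. The vector $Y[W](1)$ is continuous in $(\mu,\eta)$, and
\begin{equation}\label{eq:interior}
\Big|\eps^{-1}Y[W](1)-\Re\big(c_0\mu^{-i\omega}Y_+(1)\big)-\eta Y_0(1)\Big|\le\delta .
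\end{equation}
On this arc $|X^\perp|\lesssim\mu$, and $|W|+|W'|\lesssim\eps r^{-n/2}$ for $\mu^{1/2}\le r\le1$, with constants independent of $\delta$.
\end{proposition}

\begin{proof}
Let $L\gg1$, to be chosen in terms of $\delta$, and put $r_0=L\mu$. Implicit constants may depend on $\bar\eta$ but not on $L$. The symbol $o(1)$ refers to $\mu\to0$ with $L$ fixed, uniformly in $\eta$. The number $h$ will depend only on $L$. Since $3\le n\le6$, we will then have $|\zeta|\le C_L\eps\le\mu^{5/4}$ for small $\mu$.\\\\
\textbf{Step 1} (The core): By Lemma \ref{lem:axis}, $\hat\gamma\to\gamma_*$ on compact intervals. So $\gamma_{\mu,\zeta}$ is a graph up to $r=r_0$, and there $|X^\perp|\lesssim\mu$ by \eqref{eq:tail}. With dots denoting arclength derivatives, the third component of \eqref{eq:rescaled} is
$$
\frac{d}{ds}\big(w\dot{\hat z}\big)=\mu^2w\,(\dot{\hat x}\hat y-\dot{\hat y}\hat x).
$$
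Therefore $\mu^{-2}\hat z\to z_1$ in $C^1$ on compact intervals, where
$$
z_1(0)=0,\qquad \dot z_1=\frac1{w(\gamma_*)}\int_0^sw(\gamma_*)\,(\dot x_*y_*-\dot y_*x_*)\,ds' .
$$
By \eqref{eq:tail}, $|\dot x_*y_*-\dot y_*x_*|\lesssim(1+s)^{1-n/2}$, while $w(\gamma_*)\sim s^{n-1}$ for large $s$. Hence $|\dot z_1|\lesssim(1+s)^{2-n/2}$.

Let $v_1$ be $z_1$ regarded as a function of $r$ along $\gamma_*$, and let
$$
\mathsf y=\big(u_*(L),\ Lu_*'(L),\ L^{-2}v_1(L),\ L^{-1}v_1'(L)\big)=\sum_j\mathsf y_jf_j .
$$
The coefficients $\mathsf y_\pm$ depend only on the first two entries of $\mathsf y$, and $\mathsf y_1$ does not depend on the third. Thus
$$
\mathsf y_+=\bar{\mathsf y}_-=\tfrac12c_0L^\sigma+O(L^{1-n}),\qquad|\mathsf y_1|\lesssim L^{1-n/2}.
$$
We define $h=L^2\mathsf y_0$, which is real. Writing $Y=Y[W]$ and using Lemma \ref{lem:fundamental} (i), we obtain
\begin{equation}\label{eq:data}
Y(r_0)=\zeta r_0^{-2}f_0+\mu(\mathsf y+o(1))=\zeta Y_0(r_0)+\mu(\mathsf y+o(1)).
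\end{equation}
\textbf{Step 2} (Initial coefficients): For $r\ge r_0$ write $Y(r)=\sum_jk_j(r)Y_j(r)$. The matrix with columns $r^{-\kappa_j}Y_j(r)$ converges to $(f_j)$ as $r\to0$, and it is bounded with bounded inverse on $(0,1]$. By \eqref{eq:data} and the choice of $\zeta$,
\begin{equation}\label{eq:k}
\begin{gathered}
k_+(r_0)=\overline{k_-(r_0)}=\eps\mu^{-i\omega}\big(\tfrac12c_0+O(L^{-n/2})+o(1)\big),\\
k_0(r_0)=\eps\eta+o(\mu^3),\qquad|k_1(r_0)|\lesssim\eps r_0^{1+n/2}.
\end{gathered}
\end{equation}
Let $Y^{\rm lin}=\sum_jk_j(r_0)Y_j$. Note that $\mu^3\le\eps r_0^{3-n/2}$. From \eqref{eq:k} and \eqref{eq:kappa} we get, for small $\mu$,
$$
|Y^{\rm lin}-\eps\eta Y_0|\le K\eps r^{1-n/2}\quad\text{on }[r_0,1],
$$
with $K\ge1$ independent of $L$.\\\\
\textbf{Step 3} (Bootstrap): Assume that on an interval $[r_0,r_1]\subset[r_0,1]$
\begin{equation}\label{eq:bootstrap}
|Y-\eps\eta Y_0|\le2K\eps r^{1-n/2}.
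\end{equation}
Put $\mathsf m=|u|/r+|W'|$. All entries of $Y_0$ but the third are $O(r^2)$, so
$$
\mathsf m\lesssim\eps r^{-n/2}\le L^{-n/2},\qquad r^{-2}|\Lambda v|+|D|\lesssim\eps r^{1-n/2}\le r .
$$
By \eqref{eq:bB}, the nonlinear part of the first component of $b$ is $O(\mathsf m^2)$ and that of the second is $O(\mathsf m^2|v'|)$. Also $B(W')=\jj+O(\mathsf m^2)$. Hence \eqref{eq:graph} reads $\Lambda Y=(\mathcal A+r^4\mathcal B)Y+\mathcal N$ with
$$
|\mathcal N|\lesssim \mathsf m^2\big(r+r^{-2}|\Lambda v|+|D|\big)\lesssim\eps^2r^{1-n}.
$$
Variation of constants gives $|\Lambda k_j|\lesssim r^{-\Re\kappa_j}|\mathcal N|$. By \eqref{eq:kappa},
\begin{equation}\label{eq:duhamel}
|Y-Y^{\rm lin}|(r)\lesssim\int_{r_0}^r\Big(\frac rt\Big)^{1-n/2}\eps^2t^{1-n}\,\frac{dt}t\lesssim L^{-n/2}\,\eps r^{1-n/2}.
\end{equation}
For $L$ large this improves \eqref{eq:bootstrap}. So the graph extends to $r=1$, and \eqref{eq:bootstrap} and \eqref{eq:duhamel} hold on $[r_0,1]$. Since $\mathsf m$ is small, $x$ and $y$ remain positive.

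At $r=1$, \eqref{eq:k} and \eqref{eq:duhamel} bound the left side of \eqref{eq:interior} by $O(L^{-n/2})+o(1)$. We fix $L$ and then $\mu_0$. The last assertions follow from \eqref{eq:bootstrap} and $|X^\perp|\le|D|\lesssim\eps r^{1-n/2}\le\mu$. Continuity follows from Lemma \ref{lem:axis}.
\end{proof}

\section{The matching}

It remains to choose $\mu$, $\eta$ and $a$ so that the interior and exterior solutions have the same Cauchy data at $r=1$.

\begin{proof}[Proof of Theorem \ref{thm:profiles}]
\textbf{Step 1} (The limiting problem): Both $c_0$ and $c_*$ are non-zero, so there are $\varphi_*\in\R$ and $\eta_*>0$ with $c_0e^{i\varphi_*}=\eta_*c_*$. Define $\Phi:\R\times\R\times\R^2\to\R^4$ by
$$
\Phi(\varphi,\hat\eta,\hat a)=Y\big[\eta_*\Re(c_*e^{i\varphi}Z_+)+\hat\eta Z_0-N_{\hat a}\big](1).
$$
By \eqref{eq:cstar}, $\Phi$ vanishes at $\mathsf p_*=(0,\eta_*,\eta_*a_*)$. Its differential there is
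$$
(\varphi,\hat\eta,\hat a)\mapsto Y\big[\Re\big((i\eta_*\varphi-\hat\eta)c_*Z_+\big)+N_{\hat\eta a_*-\hat a}\big](1),
$$
which is invertible by Corollary \ref{cor:transversal}. By Brouwer's theorem, for every small closed ball $\mathsf B$ centred at $\mathsf p_*$ there is $\delta>0$ such that every continuous map within $2\delta$ of $\Phi$ on $\mathsf B$ has a zero in $\mathsf B$.\\\\
\textbf{Step 2} (Matching): Apply Proposition \ref{prop:interior} with this $\delta$ and $\bar\eta=\eta_*+1$. For $k\gg1$ and $(\varphi,\hat\eta,\hat a)\in\mathsf B$ put
$$
\mu=\exp\Big(-\frac{\varphi_*+k\pi+\varphi}\omega\Big),\qquad\eta=(-1)^k\hat\eta,\qquad a=(-1)^k\eps\hat a .
$$
Then $c_0\mu^{-i\omega}=(-1)^k\eta_*c_*e^{i\varphi}$. Let $W$ be the interior solution. By Propositions \ref{prop:exterior} and \ref{prop:interior}, the continuous map
$$
(\varphi,\hat\eta,\hat a)\mapsto(-1)^k\eps^{-1}\big(Y[W](1)-Y[W_a](1)\big)
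$$
is within $\delta+O(\eps)$ of $\Phi$ on $\mathsf B$. It therefore has a zero for all large $k$. At this zero, $W$ and $W_a$ form one solution of \eqref{eq:curve}, defined for all $s\ge0$.

Let $\Sigma_k$ be the submanifold it generates, and let $\mu_k$ be the corresponding value of $\mu$. By letting $\mathsf B$ shrink slowly as $k\to\infty$, we can arrange that $\varphi\to0$. Then $\mu_{k+1}/\mu_k\to e^{-\pi/\omega}$.\\\\
\textbf{Step 3} (Properties of $\Sigma_k$): The curve is a graph over a half-line and meets $\{xy=0\}$ only at its initial point. So $\Sigma_k$ is properly embedded and diffeomorphic to $S^p\times\R^{q+1}$. It is smooth by Lemma \ref{lem:axis}.

Away from the origin, $\sqrt{-2t}\,\Sigma_k$ is generated by the graph of
$$
\sqrt{-2t}\ W_a\Big(\frac r{\sqrt{-2t}}\Big)\sim\sum_{l\ge0}a^{(l)}(-2t)^l\,r^{1-2l}.
$$
This expansion can be differentiated, so the function is smooth on $\{r>0,\ t\le0\}$ near $t=0$. At $t=0$ it generates the cone $C_k$ over the ray $W=ar$. The same expansion gives the bounds on $\nabla^lA$. The convergence to $C_\infty$ follows from the bounds on $W$ and $W_a$ and from \eqref{eq:graph}. This proves (i).

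Since $|\zeta|\le\mu_k^{5/4}$, Lemma \ref{lem:axis} gives $\mu_k^{-1}\Sigma_k\to\Sigma_*$, and hence the lower bound on $|A|$. Finally $|H|=|X^\perp|\lesssim\mu_k$ by Propositions \ref{prop:exterior} and \ref{prop:interior}. If $H$ vanished identically, $\Sigma_k$ would be a smooth cone, that is, a plane. This proves (ii).
\end{proof}

\section{Energy estimates near an approximate solution}

From now on $\Sigma$, $C$ and $M_0$ are as in Theorem \ref{thm:blowup}, and all constants may depend on them. We write
$$
\lambda=\lambda(t)=\sqrt{-2t}.
$$
A quantity is called \emph{flat} if it is $O(\lambda^N)$ for every $N$ as $t\to0$.

\subsection{The approximate solution}

\begin{lemma}[Approximate solution]\label{lem:approximate}
There are $T>0$, a closed oriented manifold $M$, and smooth embeddings $\tilde F(t):M\to\R^{n+2}$, $t\in[-T,0)$, with images $\tilde M_t$, such that:

\noindent\emph{(i)} $\tilde M_t=\lambda\Sigma$ in $B_{1/3}$, and $\tilde M_t\to M_0$ smoothly on compact subsets of $\R^{n+2}\setminus\{0\}$.

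\noindent\emph{(ii)} $\partial_t\tilde F=\tilde J\tilde H+e$, where $e$ is normal and $\sup|\nabla^le|$ is flat for every $l$.

\noindent\emph{(iii)} $|\nabla^l\tilde A|\lesssim_l\lambda^{-1-l}$, the volume of $\tilde M_t$ is bounded, and its normal injectivity radius is $\gtrsim\lambda$.
\end{lemma}

\begin{proof}
The normal graphs of a small section $f(t)$ over $M_0\setminus B_{1/4}$ move by \eqref{eq:flow}, up to reparametrization, if and only if $\partial_tf=\mathcal F(f)$ for a certain second order differential operator $\mathcal F$. Together with $f(0)=0$, this equation determines the Taylor series of $f$ at $t=0$ by a local recursion. By Borel's lemma there is a smooth $f$ with this Taylor series.

By Theorem \ref{thm:profiles} (i), over $C\cap(B_{3/4}\setminus B_{1/4})$ the exact solution $\lambda\Sigma$ is the normal graph of a section $f^\Sigma$ which is smooth up to $t=0$ and vanishes there. So $f^\Sigma$ and $f$ have the same Taylor series. Let $\chi$ be a cut-off function equal to $1$ on $B_{1/2}$ and supported in $B_{3/4}$. We define $\tilde M_t$ as the graph of $\chi f^\Sigma+(1-\chi)f$, completed near the origin by $\lambda\Sigma$.

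The error in the normal velocity vanishes near the origin, and it is flat with all its derivatives. We parametrize $\tilde M_t$ so that the velocity is normal. Property (iii) follows from Theorem \ref{thm:profiles} (i), because $\Sigma$ and $M_0\setminus\{0\}$ are embedded.
\end{proof}

\subsection{The energy estimate}
We look for solutions of the form $F=\tilde F+\phi$, where $\phi$ is normal to $\tilde F$. We regard $\phi$ as a function with values in $\R^{n+2}$. With derivatives and volume taken in the metric of $\tilde F$, we use the scale invariant norms
$$
|\phi|_m=\sum_{l\le m}\lambda^{l-1}|\nabla^l\phi|,\qquad\|\phi\|_m^2=\lambda^{-n}\int_M|\phi|_m^2 .
$$
By Lemma \ref{lem:approximate} (iii), the manifolds $\lambda^{-1}\tilde M_t$ have uniformly bounded geometry. The Sobolev and Gagliardo--Nirenberg inequalities therefore hold for these norms with constants independent of $t$.

We recall two results of Song \cite[Theorem 1.1 and Lemma 2.4]{S}, valid for closed oriented $M$ of dimension $n\ge2$.
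\begin{itemize}
\item[(S1)] Every smooth immersion is the initial datum of a unique smooth solution of \eqref{eq:flow}. The existence time is bounded below in terms of the volume, $\|H\|_{L^{n+1/2}}$ and $\|A\|_{H^{[n/2]+1}}$. Reversing the orientation, the same holds backward in time.
\item[(S2)] Along \eqref{eq:flow}, the tensor $S=\nabla^mA$ satisfies
$$
\nabla_tS=J\Delta S+\mathcal C,\qquad\mathcal C=\sum_{i+j+l=m}\nabla^iA*\nabla^jA*\nabla^lA,
$$
where $*$ denotes universal bilinear operations built from the metric and $J$.
\end{itemize}

\begin{lemma}[Energy estimate]\label{lem:energy}
There is $\delta_0>0$ with the following property. Suppose that on a subinterval of $[-T,0)$ the images of $F=\tilde F+\phi$ move by \eqref{eq:flow}, and that $\sup|\phi|_3\le\delta_0$. Then for every $m\ge1$ there is a function $E_m(t)$ such that
\begin{equation}\label{eq:energy}
E_m\sim_m\|\phi\|_{m+2}^2,\qquad\Big|\frac{dE_m}{dt}\Big|\le\frac{C_m}{|t|}E_m+C_{m,N}|t|^N\quad\text{for all }N .
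\end{equation}
The constants do not depend on $\phi$ or on the interval.
\end{lemma}

\begin{proof}
\textbf{Step 1} (Definition of the energy): Using $dF$, we regard $(T^*M)^{\otimes(m+2)}\otimes NM$ as a subbundle of the trivial bundle with fibre $(\R^{n+2})^{\otimes(m+3)}$. The orthogonal projection $\Pi$ onto this subbundle is a smooth function of the tangent plane. Its connections are $\nabla=\Pi\,d$ and $\nabla_t=\Pi\,\partial_t$. They are metric and commute with $J$, which acts on the last factor. Objects attached to $\tilde F$ carry a tilde. We put
$$
\psi=S-\Pi\tilde S,\qquad E_m=\|\phi\|_0^2+\lambda^{2m+2-n}\int_M|\psi|^2\,d\mathrm{vol}_F .
$$
Differentiating the powers of $\lambda$ produces terms bounded by $E_m/|t|$. For the other terms we fix a time and rescale parabolically so that $\lambda=1$ at that time. Then $\tilde\Pi$, $\tilde S$, their derivatives in space and their first derivatives in time are bounded. We denote by $\mathfrak f$ any function that is flat in $L^\infty$. The rescaled volume grows at most like a power of $1/|t|$, so $\mathfrak f$ is also flat in $L^2$.\\\\
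\textbf{Step 2} (Equivalence of norms): In local coordinates, $S$ is a sum of products
$$
\partial^{k_1}F\cdots\partial^{k_d}F,\qquad k_i\ge2,\qquad\sum(k_i-1)=m+1,
$$
with coefficients that are smooth functions of $\partial F$. The term with $d=1$ is the normal projection of $\partial^{m+2}F$. In the other terms $\sum(k_i-2)\le m-1$. Since $|\phi|_2$ is bounded, the Gagliardo--Nirenberg inequality shows that, up to an error $O(\|\phi\|_{m+1})$ in $L^2$, the tensor $\psi$ is the projection of $\nabla^{m+2}\phi$ onto the normal plane of $F$.

The normal planes of $F$ and $\tilde F$ are $O(\delta_0)$ close. Since $\phi$ is normal to $\tilde F$, the part of $\nabla^{m+2}\phi$ tangent to $\tilde F$ is $O(|\phi|_{m+1})$. Hence
$$
\|\psi\|_{L^2}+\|\phi\|_{m+1}\sim\|\phi\|_{m+2}.
$$
Interpolating $\|\phi\|_{m+1}$ between $\|\phi\|_0$ and $\|\phi\|_{m+2}$ gives the first part of \eqref{eq:energy}.

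The cubic term $\mathcal C$ is a sum of products of the same kind with $\sum(k_i-2)\le m$. The same argument gives
\begin{equation}\label{eq:cubic}
\|\mathcal C-\Pi\tilde{\mathcal C}\|_{L^2}\lesssim\|\phi\|_{m+2}.
\end{equation}
\textbf{Step 3} (The velocity): There is a vector field $V$ on $M$ with
$$
\partial_t\tilde F+\partial_t\phi=JH+dF(V).
$$
As $\phi$ stays normal to $\tilde F$, we have $\langle\partial_t\phi,\partial_i\tilde F\rangle=-\langle\phi,\partial_i\partial_t\tilde F\rangle$. The component of the equation tangent to $\tilde F$ therefore determines $V$, and then the equation determines $\partial_t\phi$. Both are smooth functions of $(\phi,\nabla\phi,\nabla^2\phi,e)$ which vanish when these arguments vanish. Thus
\begin{equation}\label{eq:velocity}
|V|+|\nabla V|+|\partial_t\phi|+|\nabla\partial_t\phi|\lesssim|\phi|_3+\mathfrak f .
\end{equation}
In particular $\big|\frac d{dt}\int|\phi|^2\big|\lesssim\|\phi\|_3^2+\|\mathfrak f\|_{L^2}^2$.\\\\
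\textbf{Step 4} (The top order term): By (S2) and Lemma \ref{lem:approximate} (ii),
$$
(\nabla_t-J\Delta-\nabla_V)S=\mathcal C,\qquad(\tilde\nabla_t-\tilde J\tilde\Delta)\tilde S=\tilde{\mathcal C}+\mathfrak f .
$$
Consider
$$
\mathcal R=(\nabla_t-J\Delta-\nabla_V)\Pi\tilde S-\Pi\tilde{\mathcal C}.
$$
Every derivative here falls either on the bounded tensor $\tilde S$, or on $\Pi$ or the metric, which depend only on $dF$. Hence $\mathcal R$ is a smooth function of the derivatives of $\phi$ of order at most three, and of $\nabla\partial_t\phi$ and $V$. It is flat when all of these vanish. By \eqref{eq:velocity}, $|\mathcal R|\lesssim|\phi|_3+\mathfrak f$. Now
$$
\nabla_t\psi=J\Delta\psi+\nabla_V\psi+(\mathcal C-\Pi\tilde{\mathcal C})-\mathcal R .
$$
The operator $J\Delta$ is skew-adjoint. Also $\partial_t\,d\mathrm{vol}_F=(\operatorname{div}V)\,d\mathrm{vol}_F$, because $JH\perp H$, and this cancels the contribution of $\nabla_V\psi$. Using \eqref{eq:cubic}, we conclude that
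$$
\Big|\frac d{dt}\int_M|\psi|^2\,d\mathrm{vol}_F\Big|\lesssim\|\phi\|_{m+2}^2+\|\mathfrak f\|_{L^2}^2 .
$$
Undoing the rescaling gives the second part of \eqref{eq:energy}.
\end{proof}

\section{Construction of closed singular solutions}

\begin{proof}[Proof of Theorem \ref{thm:blowup}]
\textbf{Step 1} (Solving backward): Let $t_j\uparrow0$. By (S1) there is a solution $M_t^j$, for $t\le t_j$ close to $t_j$, with $M^j_{t_j}=\tilde M_{t_j}$. It is the normal graph of a section $\phi^j$ over $\tilde M_t$, with $\phi^j(t_j)=0$. On any interval $[t,t_j]$ where $\sup|\phi^j|_3\le\delta_0$, Lemma \ref{lem:energy} and Gronwall's inequality give, for $N\ge C_m$,
\begin{equation}\label{eq:gronwall}
\|\phi^j(t)\|_{m+2}^2\lesssim_{m,N}\int_t^{t_j}\Big(\frac{|t|}{|t'|}\Big)^{C_m}|t'|^N\,dt'\lesssim|t|^{N+1},
\end{equation}
uniformly in $j$.

Take $m=n$ and use the Sobolev inequality. After decreasing $T$, independently of $j$, we find $\sup|\phi^j|_3\le\delta_0/2$ on any such interval contained in $[-T,0)$. By \eqref{eq:gronwall}, the quantities in (S1) stay bounded on $[-T,t_j]$ for each fixed $j$. A continuity argument shows that $M^j_t$ exists and satisfies \eqref{eq:gronwall} on all of $[-T,t_j]$, for every $m$.\\\\
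\textbf{Step 2} (The limit): The equation for $\partial_t\phi^j$ bounds the time derivatives as well. So a subsequence of $\phi^j$ converges smoothly on compact subsets of $[-T,0)\times M$ to a section $\phi$, and $\sup|\phi|_m$ is flat for every $m$. The graphs $M_t$ of $\phi$ move by \eqref{eq:flow} after a reparametrization. They are embedded for $T$ small, by Lemma \ref{lem:approximate} (iii).

Since $\phi$ is flat, it suffices to check statements 1, 2 and 3 for $\tilde M_t$. Statements 1 and 2 follow from Lemma \ref{lem:approximate} (i). For statement 3,
$$
\int_{\tilde M_t}|\tilde A|^\alpha=\lambda^{n-\alpha}\int_{\Sigma\cap B_{1/(3\lambda)}}|A|^\alpha+O(1).
$$
By Proposition \ref{prop:exterior} (i), $|A|$ and the volume element of $\Sigma$ are asymptotic to those of the cone $C$, which is not a plane. The right side is therefore bounded for $\alpha<n$. For $\alpha=n$ it equals $(2c+o(1))|\log\lambda|$, where $2c$ is the integral of $|A_C|^n$ over the link of $C$.\\\\
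\textbf{Step 3} (Isotopy classes): Take the ray that generates $C$ and follow it beyond the unit ball. Then bend it so that it ends on $\{x=0\}$, parallel to the $x$-axis, and so that its projection to the $(x,y)$-plane is an embedded arc. Let $M_0$ be the set generated by this curve.

The corresponding $M_t$ is isotopic to $\Sigma_\gamma$, where $\gamma$ runs from $\{y=0\}$ to $\{x=0\}$ and has an embedded planar projection. Such an arc can be deformed to a quarter circle through arcs of the same kind. So $M_t$ is an unknotted sphere.

Given a closed connected oriented submanifold $M'$, place it far from the origin and replace $M_0$ by the oriented connected sum of $M_0$ and $M'$, taken outside the unit ball. The resulting $M_t$ is the connected sum of $M'$ with an unknotted sphere, and hence is isotopic to $M'$.
\end{proof}

\end{document}
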